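\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym,theorem}
\theoremstyle{change}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
{\theorembodyfont{\rmfamily}\newtheorem{Num}[Thm]{}}
\newcommand{\proof}{\par\medskip\rm\emph{Proof. }}
\newcommand{\qed}{\hspace*{\fill}$\Box$}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\emptyset}{\varnothing}
\begin{document}

\title{\bf Topological rigidity at infinity\\ for hyperbolic buildings with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a thick, regular, locally finite hyperbolic building of dimension at least $3$ whose chambers have finite volume but are not compact. We show that the topological space $\partial X$ determines $X$: every homeomorphism between the boundaries of two such buildings is induced by a unique isometry. As a consequence, these buildings are quasi-isometrically rigid. This applies for example to the Kac--Moody buildings of type $E_{10}$ over finite fields. The proof has two parts. We determine the top-dimensional cohomology classes of $\partial X$ which are concentrated at a single point, and we show that a building can be recovered from its Steinberg module together with the subspaces spanned by the residues of one type.
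\end{abstract}

A hyperbolic building is a CAT$(-1)$ space $X$ whose apartments are copies of hyperbolic space $\HH^n$, tessellated by the reflected images of a Coxeter polyhedron $P$. All buildings in this paper are thick, regular and locally finite. We call $X$ \emph{cusped} if $P$ has finite volume and is not compact. Examples are the buildings of Kac--Moody groups over finite fields with Weyl group of noncompact hyperbolic type, such as $E_{10}$, and the buildings of graph products of finite groups over right-angled ideal polyhedra. The main result says that Mostow rigidity holds for these spaces without a group action and without any quasiconformality assumption.

\medskip\noindent
\textbf{Theorem A}
{\em Let $X$ and $X'$ be cusped hyperbolic buildings, with $\dim(X)\geq3$. Every homeomorphism $f:\partial X\to\partial X'$ is the boundary map of a unique isometry $X\to X'$, and this isometry is an isomorphism of buildings. In particular, the homeomorphism group of $\partial X$ is the automorphism group of the building.}

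\medskip\noindent
The statement fails for the thin building $\HH^n$. It also fails for compact chambers: in the right-angled case the boundary is then a Menger compactum \cite{DO}, whatever the thickness is.

The set $\Delta$ of chambers of $X$ carries the gallery metric. This is the geometry seen by a group which acts properly, with finitely many orbits of chambers.

\medskip\noindent
\textbf{Theorem B}
{\em Let $\Delta$ and $\Delta'$ be the chamber sets of cusped hyperbolic buildings of dimension at least $3$. Every quasi-isometry $\Delta\to\Delta'$ has finite distance from a unique isomorphism of buildings. Every finitely generated group which is quasi-isometric to $\Delta$ acts properly and cocompactly on $\Delta$ by automorphisms.}

\medskip\noindent
The algebraic part of the proof works for buildings of arbitrary type. The \emph{Steinberg module} $M(\Delta)$ is the real vector space generated by the chambers, subject to the relations that the chambers of each panel add up to $0$. Let $V(\Delta)$ be its quotient by the vectors of $\ell^1$-seminorm $0$, and let $V_R\subseteq V(\Delta)$ be the subspace spanned by a residue $R$.

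\medskip\noindent
\textbf{Theorem C}
{\em Let $\Delta,\Delta'$ be buildings and let $\Phi:V(\Delta)\to V(\Delta')$ be a linear bijection. Suppose that $\Phi$ maps the family of all $V_R$ with $R$ of type $I$ onto the family of all $V_{R'}$ with $R'$ of type $I'$. If $I$ contains no connected component of the diagram of $\Delta$, then there is a unique isometry $\phi:\Delta\to\Delta'$ such that $\Phi$ maps the line spanned by each chamber $c$ to the line spanned by $\phi(c)$.}

\medskip
\medskip
For euclidean buildings, quasi-isometric rigidity is due to Kleiner and Leeb \cite{KL} and was extended by Kramer and Weiss \cite{KW}. It rests on the rigidity of homeomorphisms between nondiscrete euclidean buildings. Kramer \cite{Kr} proves the latter by reading off the combinatorics of a building from the supports of top-dimensional homology classes. That proof was the starting point for this paper. We apply the same principle to the boundary, in place of an asymptotic cone.

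For two-dimensional hyperbolic buildings with compact chambers, quasi-isometric rigidity was proved by Bourdon and Pajot \cite{BP} and by Xie \cite{Xie}, using quasiconformal analysis. In higher dimensions, L\'opez Neumann \cite{LN} computed a numerical quasi-isometry invariant in the case of compact chambers. I have found no earlier result like Theorem~A or~B for buildings with cusps. Theorem~B is the analog of Schwartz's theorem on nonuniform rank one lattices \cite{Schw}, and its reduction to a statement about boundaries follows his pattern. Topologically rigid boundaries were first constructed by Kapovich and Kleiner \cite{KK}; see \cite{HL} for Kleinian groups. Our use of shortest linear relations is similar in spirit to the use of small cut sets by Cashen and Macura \cite{CM}. The Morse theory in Section~5 refines a method which is known from the study of buildings at infinity; compare \cite{DDJMO} and the appendix of \cite{DO}. Our proof needs both a cusp and finite panels, so it says nothing about compact chambers or about infinite fields.

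\medskip\noindent\textbf{Outline of the paper.}\\
Section~1 fixes the notation. In Section~2 we determine the shortest linear relations between residues in the Steinberg module, and Section~3 deduces Theorem~C. Section~4 identifies the Steinberg module with the top cohomology of $\partial X$. The classes which are concentrated at one boundary point are studied in Section~5. Theorems~A and~B are proved in Sections~6 and~7.

We view a building as a set of chambers with a Weyl distance, as in \cite[Ch.~5]{AB}. Isomorphisms may permute the types by an isomorphism of diagrams. For CAT$(\kappa)$ spaces and their boundaries we refer to \cite{BH}.

\section{Hyperbolic buildings and their cusps}

\begin{Num}\textbf{Residues and projections.}\label{Proj}\\
Let $(W,S)$ be a Coxeter system with $S$ finite, and let $\Delta$ be a building of this type, with Weyl distance $\delta$ and gallery metric $d=\ell\circ\delta$. Our standing assumption means that every $s$-panel has $q_s+1$ chambers, where $2\leq q_s<\infty$. If $w=s_1\cdots s_k$ is reduced, then $q_w=q_{s_1}\cdots q_{s_k}$ is the number of chambers at Weyl distance $w$ from a given one. We write $s^\perp$ for the set of all generators $t\neq s$ which commute with $s$.

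Let $R$ be a residue of type $I\subseteq S$. For a chamber $c$, let $\pr_R(c)$ be the chamber of $R$ nearest to $c$ and put $w_R(c)=\delta(\pr_R(c),c)$. This is the shortest element of the coset $W_I\delta(x,c)$, for any $x\in R$. For an $s$-panel $\sigma$ there are two possibilities; see \cite[5.3]{AB}.
\begin{enumerate}
\item[(a)] The map $\pr_R$ is constant on $\sigma$. Then $w_R$ takes some value $w$ once on $\sigma$, and it takes the longer value $ws$ on the other $q_s$ chambers.
\item[(b)] The map $\pr_R$ sends $\sigma$ bijectively onto a panel of $R$. Then $w_R$ is constant on $\sigma$.
\end{enumerate}
\end{Num}

\begin{Num}\textbf{Cusped buildings.}\label{Cusped}\\
Let $n\geq2$ and let $P\subseteq\HH^n$ be a noncompact Coxeter polyhedron of finite volume. The reflections in its facets form an infinite irreducible Coxeter system $(W,S)$; see \cite{Vin}. For a building $\Delta$ of this type we put
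\[
X=(\Delta\times P)/\!\sim,\qquad (c,p)\sim(c',p)\ \text{ if $\delta(c,c')$ fixes $p$.}
\]
We identify a chamber with its copy of $P$, and we call the closed faces of the chambers \emph{cells}. Panels correspond to \emph{facets}, the cells of dimension $n-1$. Any two chambers lie in an apartment, which is an isometrically embedded copy of $\HH^n$. The retraction onto an apartment centered at a chamber $c$ is $1$-Lipschitz and preserves distances from points of $c$. It follows in the usual way that $X$ is a proper CAT$(-1)$ space in which bounded sets meet only finitely many cells; compactness of $P$ plays no role here. See \cite{GP}.
\end{Num}

\begin{Num}\textbf{Cusps and horoballs.}\label{Horoballs}\\
The stabilizer in $W$ of an ideal vertex of $P$ is a standard subgroup $W_J$ which acts cocompactly on the horospheres at this vertex. We call $J$ a \emph{cusp type} and the residues of type $J$ \emph{cusp residues}. A cusp residue $R$ is an $(n-1)$-dimensional product of irreducible euclidean buildings (possibly trees). Its chambers have a common ideal vertex, the \emph{cusp point} $\xi_R\in\partial X$. Every chamber lies in exactly one cusp residue of each cusp type.

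Choose a $W$-invariant family of closed horoballs at the ideal vertices of the tessellation of $\HH^n$. We make them so small that each has distance at least $5$ from the others, and from all chambers which do not have its center as a vertex. For a cusp residue $R$, the corresponding parts of the chambers of $R$ form a set $H_R\subseteq X$. Computing in apartments, we see that $H_R$ is a horoball of $X$ with center $\xi_R$, and that it has distance at least $5$ from the other such horoballs and from all chambers outside $R$. In particular, $\xi_R$ determines $R$.

Let $Y$ be the complement in $X$ of all the $H_R$. The part of $P$ outside the horoballs is bounded. Retracting onto an apartment, we find for each $r$ a number $N(r)$ such that
\begin{equation}\label{Bounded}
\text{a closed ball of radius $r$ with center in $Y$ meets at most $N(r)$ cells.}
\end{equation}
\end{Num}

\section{A norm on the Steinberg module}

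In this section and the next, $\Delta$ is a building of arbitrary type.

\begin{Num}\textbf{The spaces $M$ and $V$.}\label{Steinberg}\\
Let $M=M(\Delta)$ be the real vector space with generators $[c]$, for $c\in\Delta$, and relations $\sum_{c\in\sigma}[c]=0$, for all panels $\sigma$. Its dual space consists of the \emph{harmonic} functions $z:\Delta\to\RR$, those which have sum $0$ on every panel. An apartment gives a harmonic function which alternates between $1$ and $-1$ on its chambers and vanishes elsewhere. We define a seminorm on $M$ by
\[
\|u\|=\inf\Big\{\sum|a_c|\ \Big|\ u=\sum a_c[c]\Big\},
\]
where all sums are finite. Let $V=V(\Delta)$ be the associated normed space. For a residue $R$, let $M_R\subseteq M$ and $V_R\subseteq V$ be the subspaces spanned by its chambers. We put
\[
E_R[c]=\frac{(-1)^{\ell(w)}}{q_w}\,[\pr_R(c)],\qquad\text{where }w=w_R(c).
\]
The coefficients are those of the familiar Iwahori-fixed vector in the Steinberg representation. By \ref{Proj}, this formula sends the sum over a panel either to $0$ or to a multiple of the sum over a panel of $R$. Hence it defines a linear map $E_R:M(\Delta)\to M(R)$ which is left inverse to the natural map $M(R)\to M(\Delta)$. Neither map increases the seminorm. We may therefore identify $M(R)=M_R$ and $V(R)=V_R$, and the norm on $V_R$ can be computed with chambers of $R$ only. As the image of a continuous projection, $V_R$ is closed in $V$. Taking $R=\{c\}$, we get $\|[c]\|=1$.
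\end{Num}

The next lemma goes back to Borel and Serre \cite{BS}. Its proof uses the retraction from infinity which also appears in \cite[Sec.~7]{Kr}.

\begin{Lem}\label{Euclid}
If $\Delta$ is a nontrivial product of irreducible euclidean buildings, then $M(\Delta)=V(\Delta)$, and this space has infinite dimension.

\proof
Fix an apartment $A$ and a chamber $\omega$ at infinity of $A$. Let $\rho:\Delta\to A$ be the associated retraction. Every chamber lies in an apartment which has $\omega$ at infinity, and $\rho$ is bijective on each such apartment. Let $\sigma$ be a panel, with $\rho(\sigma)=\{a,b\}$, where $a$ lies on the same side of the wall as $\omega$. Exactly one chamber of $\sigma$ lies over $a$, and the others lie over $b$. So the class of a chamber over $a$ is a linear combination of classes of chambers over $b$. Also, the fiber over $b$ maps onto the fiber over $a$, at least two-to-one. Iterating this towards $\omega$, we see that all fibers are infinite.

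Given finitely many chambers of $A$, there is a chamber $b$, far out in the direction opposite $\omega$, which can be reached from each of them by a gallery that crosses walls only away from $\omega$. Hence every $u\in M$ can be written as $u=\sum a_c[c]$, with all $c$ in one fiber of $\rho$. An apartment through $c$ and $\omega$ meets this fiber only in $c$. Evaluating its harmonic function on $u$, we obtain $|a_c|\leq\|u\|$. Both claims follow.
\qed
\end{Lem}

\begin{Lem}\label{Mass}
Let $R$ be a residue, $Z\subseteq R$ and $\theta<1$. Let $T:V_R\to V$ be linear, with $\|T[c]\|\leq1$ for $c\in Z$ and $\|T[c]\|\leq\theta$ for $c\in R-Z$. Suppose that $u=\sum_{c\in R}a_c[c]$ satisfies $\|Tu\|=\|u\|$ and $\sum|a_c|\leq\|u\|+\eps$. Then
\[
\sum_{c\in R-Z}|a_c|\leq\frac{\eps}{1-\theta}.
\]
\proof
We have $\|u\|=\|Tu\|\leq\sum_{c\in R}|a_c|-(1-\theta)\sum_{c\in R-Z}|a_c|$.
\qed
\end{Lem}

\begin{Lem}\label{Intersect}
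For residues $R$ and $Q$ we have $V_R\cap V_Q=V_{R\cap Q}$, where we put $V_\emptyset=0$. In particular, $[c]\in V_R$ holds only for $c\in R$.

\proof
Let $u\in V_R\cap V_Q$. Lemma \ref{Mass}, with $T=E_Q$, $Z=R\cap Q$ and $\theta=1/2$, shows that $u$ is in the closure of $V_{R\cap Q}$. This subspace is closed, since $R\cap Q$ is a residue or empty.
\qed
\end{Lem}

\begin{Num}\textbf{Relations.}\label{RelDef}\\
For a proper subset $I\subseteq S$ we put
\[
q(I)=\min\{q_s\mid s\in S-I\}\quad\text{and}\quad S(I)=\{s\in S-I\mid q_s=q(I)\}.
\]
A \emph{relation} between distinct residues $R_0,\ldots,R_m$ of type $I$ is a tuple of vectors $u_i\in V_{R_i}$ with $u_0+\cdots+u_m=0$. If $s\in S(I)$, then the chambers of an $s$-panel lie in $q(I)+1$ distinct residues of type $I$, and their classes form a relation. We call it a \emph{panel relation}.
\end{Num}

\begin{Prop}[Shortest relations]\label{Relations}
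Put $q=q(I)$. Let $(u_0,\ldots,u_m)$ be a relation between distinct residues $R_0,\ldots,R_m$ of type $I$, with all $u_i\neq0$. Then $m\geq q$. If $m=q$, then there is an $s\in S(I)$ such that the following hold.
\begin{enumerate}
\item[(1)] The chambers of $R_0$ which have a neighbor in $R_1$ form a residue $Q$ of type $I\cap s^\perp$. The $s$-panel through any chamber of $Q$ has one chamber in each $R_i$.
\item[(2)] The relation is a linear combination of these panel relations. In particular, $u_0\in V_Q$.
\end{enumerate}

\proof
Let $i\neq j$ and $c\in R_j$. The element $w=w_{R_i}(c)$ involves a generator outside $I$. Hence $q_w\geq q$, and $q_w\geq q+1$ unless $w\in S(I)$. Applying $E_{R_i}$ to the relation, we get
\[
\|u_i\|\leq\sum_{j\neq i}\|E_{R_i}u_j\|\leq\frac1q\sum_{j\neq i}\|u_j\|.
\]
For an index $i$ where $\|u_i\|$ is maximal, this gives $m\geq q$.

Suppose that $m=q$. The same inequality shows first that all $u_j$ have the same norm, and then that $\|qE_{R_i}u_j\|=\|u_j\|$ for all $i\neq j$. So \ref{Mass} applies to $u_j$, with $T=qE_{R_i}$, $\theta=q/(q+1)$ and
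\[
Z=Z_{ji}=\{c\in R_j\mid w_{R_i}(c)\in S(I)\}.
\]
In particular, no $Z_{ji}$ is empty. Using the same almost optimal expression of $u_0$ for all $i$, we also see that $u_0$ is in the closure of the span of $Q=Z_{01}\cap\cdots\cap Z_{0q}$. Thus $Q$ contains a chamber $c$.

For $i\geq1$, let $c_i\in R_i$ be the neighbor of $c$, and put $s_i=\delta(c_i,c)\in S(I)$. Since $Z_{ji}\neq\emptyset$, the residues $R_i$ and $R_j$ lie in a common residue of type $I\cup\{t\}$, for some $t$. If $s_i\neq s_j$, then $\delta(c_i,c_j)=s_is_j\notin W_{I\cup\{t\}}$, which is impossible. So all $s_i$ are equal to one generator $s$, and $\{c,c_1,\ldots,c_q\}$ is an $s$-panel.

Let $x\in R_0$ and $v=\delta(c,x)\in W_I$. Then $\delta(c_i,x)=sv$. Hence $x$ has a neighbor in $R_i$ if and only if $W_Isv=W_Is$, and in this case $w_{R_i}(x)=s$. The condition says that $v$ lies in $W_I\cap sW_Is=W_{I\cap s^\perp}$. It does not depend on $i$, and (1) follows. Since $V_Q$ is closed, we have $u_0\in V_Q$. We can therefore subtract a linear combination of the panel relations in (1) so that the first entry becomes $0$. What remains has at most $q$ nonzero entries, and it vanishes by the first part of the proof.
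\qed
\end{Prop}

\section{Recovering a building from its Steinberg module}

Let $\Delta$ and $\Delta'$ be buildings of types $(W,S)$ and $(W',S')$, and let $\Phi:V(\Delta)\to V(\Delta')$ be a linear bijection. We do not assume that $\Phi$ is continuous. Let $\mathcal T$ and $\mathcal T'$ be nonempty sets of subsets of $S$ and $S'$. We say that $\Phi$ \emph{matches} $\mathcal T$ with $\mathcal T'$ if it maps the family of all $V_R$ with $R$ of a type in $\mathcal T$ onto the corresponding family for $\mathcal T'$. A single type $I$ is \emph{matched} (with $I'$) if $\Phi$ matches $\{I\}$ with some $\{I'\}$. For $I\neq S$ we put
\[
I^+=I\cup S(I)\quad\text{and}\quad I^-=I\cap\bigcap_{s\in S(I)}s^\perp.
\]

\begin{Lem}\label{Match}
{\rm(a)} If $\Phi$ matches $\mathcal T$ with $\mathcal T'$, then $\bigcap\mathcal T$ is matched with $\bigcap\mathcal T'$. In particular, the intersection of two matched types is matched.

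{\rm(b)} If $I\neq S$ is matched with $I'$, then $I'\neq S'$ and $q(I)=q(I')$, and the types $I^-$ and $I^+$ are matched.

\proof
(a) By \ref{Intersect}, the minimal nonzero subspaces among the finite intersections of members of the family for $\mathcal T$ are the $V_R$ with $R$ of type $\bigcap\mathcal T$.

(b) There is more than one residue of type $I$, so $I'\neq S'$. By \ref{RelDef} and \ref{Relations}, the least number of residues of type $I$ which carry a nonzero relation is $q(I)+1$. Hence $q(I)=q(I')=q$, and $\Phi$ induces a bijection between the sets of $q+1$ residues which carry a nonzero relation. For such a set $\{R_0,\ldots,R_q\}$, the entries $u_0$ of all its relations form a subspace $V_Q$, where $Q$ has type $I\cap s^\perp$ for some $s\in S(I)$. Every residue $Q$ of such a type occurs in this way: start with the $s$-panel through one of its chambers. Thus $\Phi$ matches $\{I\cap s^\perp\mid s\in S(I)\}$ with the corresponding set for $I'$, and $I^-$ is matched by (a).

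Membership in a common set $\{R_0,\ldots,R_q\}$ as above generates an equivalence relation on the residues of type $I$. The unions of the equivalence classes are the residues of type $I^+$. Taking sums of subspaces, we see that $I^+$ is matched.
\qed
\end{Lem}

The following is Theorem~C.

\begin{Thm}\label{ThmC}
Suppose that some matched type contains no connected component of the diagram of $\Delta$. Then there is a unique bijection $\phi:\Delta\to\Delta'$ with $\Phi[c]\in\RR[\phi(c)]$ for all $c$. It is an isometry for the gallery metrics, and it maps panels onto panels.

\proof
By \ref{Match}(a) there is a smallest matched type $I_0$. Put $I_{k+1}=I_k^+$ as long as $I_k\neq S$. These types are matched, and so are the types $I_k^-$. Hence $I_0\subseteq I_k^-$, so $I_0$ commutes with $S(I_k)$. The sets $S(I_k)$ cover $S-I_0$. Therefore $I_0$ is a union of connected components of the diagram, and our assumption gives $I_0=\emptyset$. By \ref{Intersect}, distinct chambers span distinct lines. So $\emptyset$ is matched with $\emptyset$, and this defines $\phi$.

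Let $\{c_0,\ldots,c_q\}$ be an $s$-panel, and choose $k$ with $s\in S(I_k)$. Let $I_k$ be matched with $I_k'$, and let $R_i'$ be the residue of type $I_k'$ through $\phi(c_i)$. The vectors $\Phi[c_i]$ form a relation between the distinct residues $R_i'$, and $q=q(I_k')$. We apply \ref{Relations} in $\Delta'$. It gives $[\phi(c_0)]\in V_Q$, whence $\phi(c_0)\in Q$. So a panel $\sigma$ through $\phi(c_0)$ has one chamber in each $R_i'$. Our relation and a suitable multiple of the panel relation of $\sigma$ have the same first entry. Their difference has at most $q$ nonzero entries, so it vanishes. Thus $\sigma=\{\phi(c_0),\ldots,\phi(c_q)\}$. The same argument applies to $\Phi^{-1}$, and hence $\phi$ is an isometry.
\qed
\end{Thm}

\section{The top cohomology of the boundary}

From now on, $X$ is a cusped hyperbolic building of dimension $n\geq2$, with chamber set $\Delta$. We use Alexander--Spanier cohomology, with real coefficients unless stated otherwise.

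\begin{Num}\textbf{The Steinberg module as a cohomology group.}\label{Cohomology}\\
The interior of a $k$-dimensional cell is homeomorphic to $\RR^k$. So $H^*_c(X)$ is computed by the finitely supported cellular cochains. We orient all chambers by a fixed orientation of $P$. The coboundary of a facet is then, up to sign, the sum of the chambers in its panel. Since $\bar X=X\cup\partial X$ is compact and contractible, the connecting homomorphism gives
\[
H^{n-1}(\partial X)\cong H^n_c(X)=M,\qquad\text{and}\qquad H^k(\partial X)=0\text{ for }k\geq n.
\]
We identify $H^{n-1}(\partial X)$ with $M$. The image of the integral cohomology is the $\ZZ$-span of the classes $[c]$.

For $U\subseteq\bar X$, let $M[U]\subseteq M$ be the span of the chambers which meet $U$. For $\xi\in\partial X$ we define
\[
L_\xi=\{u\in H^{n-1}(\partial X)\mid u|_F=0\text{ for all compact }F\subseteq\partial X-\xi\}.
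\]
This subspace depends only on the topology of $\partial X$.
\end{Num}

\begin{Lem}\label{Easy}
{\rm(a)} If $U$ is an open neighborhood of $\xi$ in $\bar X$, then $L_\xi\subseteq M[U]$.

{\rm(b)} If $R$ is a cusp residue, then $M_R\subseteq L_{\xi_R}$.

\proof
(a) A class $u\in L_\xi$ vanishes on $\partial X-U$, so it comes from $H^{n-1}_c(U\cap\partial X)$. By naturality of the connecting homomorphism, it lies in the image of $H^n_c(U\cap X)\to H_c^n(X)$. Let $U_0$ be the complement of the $(n-1)$-skeleton in $U\cap X$. Then $H^n_c(U_0)\to H^n_c(U\cap X)$ is onto, and the image of $H^n_c(U_0)$ in $M$ is contained in $M[U]$.

(b) Let $c\in R$ and let $F\subseteq\partial X-\xi_R$ be compact and nonempty. Let $Z\subseteq\bar X$ be the union of $F$ and all rays from a base point to $F$. This set is compact and contractible, and it does not contain $\xi_R$. Since $\xi_R$ is an ideal vertex of $c$, some open ball in the interior of $c$ misses $Z$. The class $[c]\in H^n_c(X)$ comes from this ball, so it restricts to $0$ in $H^n_c(Z-F)$. The connecting homomorphism $H^{n-1}(F)\to H^n_c(Z-F)$ is injective. Hence $[c]$ vanishes on $F$.
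\qed
\end{Lem}

\section{Localization of cohomology classes}

We now bound $L_\xi$ from above. The idea is that a class which can be represented in two places can also be represented near a convex set lying between them.

Throughout this section, $K$ is either one of the horoballs $H_R$, or a closed ball of radius $1$ whose center has distance at least $2$ from all these horoballs. We put $h(x)=d(x,K)$ and we let $p:X\to K$ be the nearest point projection, which is $1$-Lipschitz.

\begin{Num}\textbf{Estimates in a cell.}\label{Estimates}\\
Each cell lies in an apartment which contains the center of $K$ (at infinity, if $K$ is a horoball). On this apartment, $h$ and $p$ are the distance from and the projection to a ball or horoball of $\HH^n$. Outside $K$, the derivative of $p$ has norm at most $e^{-h}$. Along a geodesic outside $K$, the function $\cosh(h+1)$ (for a ball) or $e^h$ (for a horoball) is equal to its second derivative. Therefore, if $y$ minimizes $h$ on a segment $[x,y]$ in a cell and $h(y)>0$, then
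\begin{equation}\label{Drop}
h(x)\geq h(y)+\log\cosh d(x,y).
\end{equation}
If $h\geq a>0$ on a segment in a cell, it follows that the $p$-image of the segment has length at most
\begin{equation}\label{Short}
e^{-a}\int_\RR\frac{dt}{\cosh t}\leq4e^{-a}.
\end{equation}
Suppose next that $x$ and $y$ lie in the same horoball $H_Q$ and that $h(x),h(y)\geq a>0$. Then $H_Q$ is disjoint from $K$. The ray from $x$ to $\xi_Q$ lies in a chamber, and at time $t$ it satisfies $h\geq\max\{t,a-t\}\geq a/2$. The same holds for $y$, and the two rays come arbitrarily close to each other. So (\ref{Short}) gives
\begin{equation}\label{Cusp}
d(p(x),p(y))\leq8e^{-a/2}.
\end{equation}
\end{Num}

\begin{Num}\textbf{Descending chains.}\label{Chains}\\
Fix an integer $r\geq1$. A cell is \emph{low} if it contains a point with $h<r$, and \emph{high} otherwise. A high cell does not have the center of $K$ as an ideal vertex, so $h$ is proper on it. By (\ref{Drop}), the minimum of $h$ on a high cell is attained at a unique point, the \emph{foot} of the cell. We write $x\to y$ if $y\neq x$ and $y$ is the foot of a high cell containing $x$. Then $h(x)>h(y)\geq r$.
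\end{Num}

\begin{Lem}\label{Drift}
There is a constant $C$, independent of $K$ and $r$, such that every chain $x_0\to x_1\to\cdots\to x_m$ satisfies
\[
d(p(x_0),p(x_m))\leq Ce^{-r/2}.
\]
There are no infinite chains $x_0\to x_1\to\cdots$.

\proof
We call a step $x_i\to x_{i+1}$ \emph{ordinary} unless both points lie in the same horoball $H_Q$. Put $N=N(1)+1$, as in (\ref{Bounded}). If $x_j\in Y$ and $j+N\leq m$, then the points $x_{j+1},\ldots,x_{j+N}$ are feet of distinct cells, so one of them has distance more than $1$ from $x_j$. An ordinary step either has an endpoint in $Y$ or joins two different horoballs. Hence, among any $N+1$ consecutive steps which begin with an ordinary one, there is a step of length at least $1/N$. By (\ref{Drop}), this step lowers $h$ by at least $\log\cosh(1/N)$. So there is a number $N_1$, depending only on $N$, such that for each integer $k$ at most $N_1$ ordinary steps start in the layer $\{k\leq h<k+1\}$.

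We cut the chain into pieces: the ordinary steps, and the maximal runs of steps which are not ordinary. Each run lies in a single horoball, and it ends at $x_m$ or at the start of an ordinary step. Since $h$ decreases along the chain, at most $2(N_1+1)$ pieces end in the $k$th layer. By (\ref{Short}) and (\ref{Cusp}), each of them moves the projection by at most $8e^{-k/2}$. Summation over $k\geq r$ gives the estimate.

Along an infinite chain, both $h$ and $p$ would be bounded. The chain would then lie in a bounded set, which contains only finitely many feet.
\qed
\end{Lem}

We need the following theorem of Schulz \cite[Thm.~A and Sec.~3]{Schu}. \emph{Let $v$ be a point in a spherical building of dimension $k$, with its CAT$(1)$ metric. The subcomplex consisting of the closed simplices which miss the open ball $B_{\pi/2}(v)$ is $(k-1)$-connected.}

\begin{Lem}\label{Extend}
Let $x$ be the foot of a high cell and let $Q$ be the finite residue of all chambers containing $x$. Call a cell containing $x$ \emph{descending} if it has a point with $h<h(x)$. Let $z$ be a function on the descending chambers which has sum $0$ at every descending facet. Then $z$ extends to a harmonic function on $Q$.

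\proof
Let $F$ be the cell which has $x$ in its interior. Then $x$ minimizes $h$ on $F$. So $F$ is not a chamber, and the direction $v$ from $x$ to the center of $K$ is perpendicular to $F$. The space of directions is the spherical join $\Sigma_xX=\Sigma_xF*|Q|$, where $|Q|$ is the CAT$(1)$ realization of the spherical building $Q$. Thus $v\in|Q|$. By the first variation formula and the convexity of $h$, a cell containing $x$ is descending if and only if its simplex in $|Q|$ meets $B_{\pi/2}(v)$. Let $\Lambda$ be the subcomplex formed by the other simplices, and put $k=\dim|Q|$.

If $k=0$, then $Q$ is a panel with just one descending chamber, and the claim is clear. If $k\geq1$, we orient the simplices by ordering the types and regard $z$ as a $k$-chain. By assumption, its boundary lies in $\Lambda$. By Schulz's theorem, this is also the boundary of a $k$-chain $z_1$ in $\Lambda$. The cycle $z-z_1$ is the required harmonic function.
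\qed
\end{Lem}

\begin{Prop}[Localization]\label{Localize}
Let $U_1,U_2\subseteq X$ be sets such that the distance between $p(U_1)$ and $p(U_2)$ is greater than $2Ce^{-r/2}$. Then $M[U_1]\cap M[U_2]$ is contained in the span of the low chambers.

\proof
Let $u\in M[U_1]\cap M[U_2]$. It suffices to show that $z(u)=0$ for every harmonic function $z$ which vanishes on the low chambers. We construct a harmonic function $z'$ which agrees with $z$ on the chambers meeting $U_1$ and vanishes on the chambers meeting $U_2$. Then $z(u)=z'(u)=0$.

Let $\Omega_i$ consist of $U_i$ and all points which can be reached from $U_i$ by a chain. By \ref{Drift}, the sets $\Omega_1$ and $\Omega_2$ are disjoint. A chamber which meets $\Omega_i$ is low or has its foot in $\Omega_i$. We put $z'=z$ on the high chambers with foot in $\Omega_1$, and $z'=0$ on the high chambers with foot in $\Omega_2$ and on the low chambers. Then $z'=z$ on all chambers meeting $\Omega_1$, and $z'=0$ on all chambers meeting $\Omega_2$. So $z'$ has sum $0$ at the high facets with foot in $\Omega_1\cup\Omega_2$. It also has sum $0$ at the low facets, since all chambers containing such a facet are low.

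We treat the remaining feet $x$ by induction on the relation $\to$, which is well-founded by \ref{Drift}. At stage $x$ we define $z'$ on the chambers with foot $x$, in such a way that the sum is $0$ at the facets with foot $x$. A cell containing $x$ is either descending or has foot $x$. A descending cell is low or has a foot $y$ with $x\to y$. Thus $z'$ is already defined on the descending chambers, and it has sum $0$ at the descending facets. Lemma \ref{Extend} now provides the values on the chambers with foot $x$.
\qed
\end{Prop}

\begin{Thm}\label{Local}
If $R$ is a cusp residue, then $L_{\xi_R}=M_R$, and this space has infinite dimension. If $\xi\in\partial X$ is not a cusp point, then $L_\xi$ has finite dimension.

\proof
Let $u\in L_{\xi_R}$. We take $K=H_R$ and $r=1$, so that the low chambers are precisely the chambers of $R$. Choose a finite set $U_1\subseteq X$ with $u\in M[U_1]$, and let $B$ be the closed $2C$-neighborhood of $p(U_1)$ in $K$. The set $p^{-1}(B)$ does not accumulate at $\xi_R$. Otherwise, there would be points $x_j\notin K$ converging to $\xi_R$ such that $p(x_j)$ converges to some $y\in K$. The segments $[p(x_j),x_j]$, on which $h$ grows at unit speed, would converge to the ray from $y$ to $\xi_R$, on which $h=0$. So $\xi_R$ has an open neighborhood $U$ which misses $p^{-1}(B)$. By \ref{Easy}(a) and \ref{Localize}, with $U_2=U\cap X$, we get $u\in M_R$. Together with \ref{Easy}(b) and \ref{Euclid}, this proves the first claim.

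Now let $\gamma$ be a ray whose endpoint $\xi$ is not a cusp point. The $2$-neighborhoods of the $H_R$ are horoballs at mutual distance at least $1$, and $\gamma$ does not stay in one of them forever. So there are arbitrarily large $t$ for which $K=\bar B_1(\gamma(t))$ is admissible. Fix $r$ with $2Ce^{-r/2}<1$. Given finitely many elements of $L_\xi$, choose a finite set $U_1$ such that they lie in $M[U_1]$. If $t$ is large, then $p(U_1)$ lies within distance $1/2$ of $\gamma(t-1)$. We then choose an open neighborhood $U$ of $\xi$ such that $p(U\cap X)$ lies within distance $1/2$ of $\gamma(t+1)$. By \ref{Easy}(a) and \ref{Localize}, the given elements lie in the span of the chambers meeting $\bar B_{r+1}(\gamma(t))$. Hence $\dim L_\xi\leq N(r+1)$.
\qed
\end{Thm}

\section{Topological rigidity of the boundary}

Let $X$ and $X'$ be cusped hyperbolic buildings and let $f:\partial X\to\partial X'$ be a homeomorphism. By \ref{Cohomology}, the buildings have the same dimension $n$, and we obtain a linear bijection
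\[
\Phi=(f^{-1})^*:M(\Delta)\to M(\Delta')
\]
with $\Phi(L_\xi)=L_{f(\xi)}$. By \ref{Local}, there is a bijection $R\mapsto R'$ between the cusp residues such that
\[
f(\xi_R)=\xi_{R'}\quad\text{and}\quad\Phi(M_R)=M_{R'}.
\]

\begin{Lem}\label{Spherical}
There are types $I$ and $I'$, contained in all cusp types of $\Delta$ and $\Delta'$, respectively, such that $W_I$ is finite and $\Phi$ maps the family of all $M_Q$ with $Q$ of type $I$ onto the family of all $M_{Q'}$ with $Q'$ of type $I'$.

\proof
We cannot apply \ref{Match} directly, since $\Phi$ is so far only defined on $M$. However, $M_R\to V_R$ is bijective for every cusp residue $R$, by \ref{Euclid}. This has two consequences. First, \ref{Intersect} holds in $M$ for residues which are contained in cusp residues. Second, the shortest relations between the cusp residues of one type are the same in $M$ and in $V$. Indeed, a relation in $M$ is also one in $V$, with the same nonzero entries, and a shortest relation in $V$ is a combination of panel relations, so it holds in $M$. These are the only facts used in the proofs of \ref{Match}(a) and of the statement about $I^-$ in \ref{Match}(b).

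The polyhedron $P$ has more than one ideal vertex if and only if $M_R\cap M_Q\neq0$ for two distinct cusp residues $R,Q$. So this holds for both buildings or for neither. If it holds, we let $I$ be the intersection of all cusp types and argue as in \ref{Match}(a). If $P$ has only one ideal vertex $v$, with cusp type $J$, we put $I=J^-$ and argue as in \ref{Match}(b). In the second case, $W_I$ fixes $v$ and $s(v)\neq v$, for $s\in S(J)$. So in both cases $W_I$ stabilizes two disjoint horoballs of $\HH^n$. Hence it fixes a point and is finite.
\qed
\end{Lem}

\begin{Prop}\label{Chambers}
There is an isometry $\phi:\Delta\to\Delta'$ which maps panels onto panels, such that $\phi(R)=R'$ for every cusp residue $R$.

\proof
Let $R$ be a cusp residue, of type $J$. By \ref{Euclid}, $\Phi$ restricts to a linear bijection $V(R)\to V(R')$. We have $M_Q\subseteq M_R$ if and only if $Q\subseteq R$, so this restriction matches the type $I$ from \ref{Spherical} with $I'$. Every connected component of $J$ generates an infinite group, so none is contained in $I$. By \ref{ThmC}, $\Phi$ maps the lines spanned by the chambers of $R$ onto the lines spanned by the chambers of $R'$.

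Every chamber lies in a cusp residue, and distinct chambers span distinct lines. So there is a bijection $\phi:\Delta\to\Delta'$ with $\phi(R)=R'$ and
\[
\Phi[c]=\lambda_c[\phi(c)],\qquad\lambda_c\neq0.
\]
Since $\Phi$ is induced by a homeomorphism, $\Phi[c]$ is an integral linear combination of chambers. We evaluate on it the harmonic function of an apartment through $\phi(c)$ and find that $\lambda_c\in\ZZ$. By symmetry, $\lambda_c=\pm1$. Thus $\Phi$ preserves the seminorm and induces a linear bijection $V(\Delta)\to V(\Delta')$, for which the type $\emptyset$ is matched. A second application of \ref{ThmC} finishes the proof.
\qed
\end{Prop}

Up to this point we have only used that $n\geq2$. The next step needs $n\geq3$, since hyperbolic polygons can be deformed.

\begin{Lem}\label{Types}
If $n\geq3$, then $\phi$ is an isomorphism of buildings, and it is induced by an isometry $X\to X'$.

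\proof
For each chamber $c$ there is a bijection $\tau_c:S\to S'$ such that $\phi$ maps the $s$-panel at $c$ to the $\tau_c(s)$-panel at $\phi(c)$. Let $s\neq t$, and let $x$ and $y$ be chambers with $\delta(c,x)=s$ and $\delta(c,y)=t$. Consider the chambers $e$ such that each of $x,y$ lies on a minimal gallery from $c$ to $e$. For such a chamber, $\delta(c,e)$ is shortened on the left by both $s$ and $t$. Hence the order $m_{st}$ of $st$ is finite and $d(c,e)\geq m_{st}$, with equality only if $\delta(c,e)$ is the longest element of $W_{\{s,t\}}$. Conversely, if $m_{st}$ is finite, then an apartment through $x,c,y$ contains such a chamber $e$ with $d(c,e)=m_{st}$. This describes $m_{st}$ in metric terms, so $\tau_c$ is an isomorphism of diagrams. If $m_{st}$ is finite and $d(c,e)=m_{st}$, then the second step of the minimal gallery from $c$ through $x$ to $e$ has type $t$. Applying $\phi$, we see that
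\begin{equation}\label{Tau}
\tau_x(t)=\tau_c(t)\quad\text{if $t=s$ or $m_{st}<\infty$.}
\end{equation}

By Mostow--Prasad rigidity \cite{Pra}, an isometry $g_c$ of $\HH^n$ conjugates each $s\in S$ to $\tau_c(s)$. Then $g_c(P)=w(P')$ for some $w\in W'$ which normalizes $S'$. Since $W'$ is infinite and irreducible, we have $w=1$. By (\ref{Tau}), the symmetry $g_x^{-1}g_c$ of $P$ preserves the facet of type $s$ and each facet adjacent to it. The facet of type $s$ is a polyhedron of finite volume and of dimension at least $2$, so the normal vectors of all these facets span $\RR^{n,1}$. Hence $g_x=g_c$. It follows that $g=g_c$ and $\tau_c$ do not depend on $c$. So $\phi$ is an isomorphism of buildings, and $(c,a)\mapsto(\phi(c),g(a))$ is an isometry $X\to X'$.
\qed
\end{Lem}

\medskip\emph{Proof of Theorem~A.}
The boundary map of the isometry from \ref{Types} agrees with $f$ on all cusp points, by \ref{Chambers}. The cusp points are dense in the boundary of every apartment. The union of these boundaries is dense in $\partial X$, because each initial segment of a ray lies in an apartment and can be extended there. So the two maps agree everywhere. An isometry of $X$ which fixes $\partial X$ pointwise preserves every geodesic line. Every point is the intersection of two lines, so this isometry is the identity. This proves uniqueness.
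\qed

\section{Cusped buildings are quasi-isometrically rigid}

We regard $\Delta$ as a graph, in which adjacent chambers are joined by an edge of length~$1$.

\begin{Num}\textbf{Relative hyperbolicity.}\label{RelHyp}\\
The \emph{combinatorial horoball} over a residue $R$ is the graph with vertex set $R\times\{0,1,2,\ldots\}$, with edges of length $1$ from $(c,k)$ to $(c,k+1)$, and with edges of length $e^{-k}$ from $(c,k)$ to $(c',k)$ for adjacent $c,c'$. Let $\hat\Delta$ be obtained by attaching such a horoball to every cusp residue. The horoball $H_R$ is the product of the euclidean building $R$ with a ray, with the metric $e^{-2t}dx^2+dt^2$. From this and (\ref{Bounded}) we obtain a quasi-isometry $\hat\Delta\to X$ which sends the vertical rays over $R$ to rays with endpoint $\xi_R$. So $\hat\Delta$ is Gromov hyperbolic.

By \cite[Thm.~1.1]{Sis}, this is equivalent to $\Delta$ being asymptotically tree-graded with respect to its cusp residues. We use two consequences, both due to Dru\c tu and Sapir \cite[Secs.~4 and~5]{DS}.
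\begin{enumerate}
\item[(a)] For each $D$, the intersections of the $D$-neighborhoods of two distinct cusp residues have uniformly bounded diameter.
\item[(b)] For $k\geq2$, the image of a quasi-isometric embedding $\RR^k\to\Delta$ lies in the $D$-neighborhood of a cusp residue, where $D$ depends only on $\Delta$, $k$ and the constants of the embedding.
\end{enumerate}
\end{Num}

\begin{Thm}\label{QI}
Let $\Delta,\Delta'$ be the chamber sets of cusped hyperbolic buildings of dimension at least $3$, and let $\psi:\Delta\to\Delta'$ be a quasi-isometry. There is a unique isomorphism $\phi$ at finite distance from $\psi$. The distance is bounded in terms of the buildings and the constants of $\psi$.

\proof
All constants below depend only on these data. Let $R$ be a cusp residue. Its apartments are euclidean spaces of dimension at least $2$, so each of them is mapped into the $D$-neighborhood of a cusp residue, by \ref{RelHyp}(b). For any two apartments of $R$ there is a third one which shares a sector with each of them. By \ref{RelHyp}(a), the same cusp residue $R'$ therefore serves for all apartments of $R$. We apply this also to a quasi-inverse of $\psi$. It follows that $R\mapsto R'$ is a bijection and that the Hausdorff distance between $\psi(R)$ and $R'$ is uniformly bounded.

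The maps $(c,k)\mapsto(\pr_{R'}(\psi(c)),k)$ on the combinatorial horoballs are uniformly Lipschitz on the vertices, and so are the corresponding maps for the quasi-inverse. Together with $\psi$, they give a quasi-isometry $\hat\Delta\to\hat\Delta'$. It induces a homeomorphism $\partial X\to\partial X'$ which sends $\xi_R$ to $\xi_{R'}$. Theorem~A yields an isomorphism $\phi$ with $\phi(R)=R'$ for all $R$.

Let $c$ be a chamber. Choose a cusp residue $R$ containing $c$, and a cusp residue $Q\neq R$ containing a neighbor of $c$. Both $\psi(c)$ and $\phi(c)$ lie uniformly close to $R'$ and to $Q'$. By \ref{RelHyp}(a), their distance is uniformly bounded. Finally, two isomorphisms at finite distance from each other agree on the cusp points, so they are equal.
\qed
\end{Thm}

\medskip\emph{Proof of Theorem~B.}
The first statement is \ref{QI}. Let $G$ be a finitely generated group which is quasi-isometric to $\Delta$. Its left translations give quasi-isometries $\psi_g$ of $\Delta$ with uniform constants, and $\psi_g\psi_{g'}$ has finite distance from $\psi_{gg'}$. By \ref{QI}, the $\psi_g$ are uniformly close to automorphisms $\phi_g$, and $g\mapsto\phi_g$ is a homomorphism by uniqueness. An orbit map of this action has finite distance from the given quasi-isometry $G\to\Delta$. So the action is proper and cocompact.
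\qed

\begin{Num}\textbf{Examples}\\
(a) The Weyl group of type $E_{10}$ is generated by the reflections in a simplex in $\HH^9$ with one ideal vertex. So Theorems~A and~B apply to the Kac--Moody building of $E_{10}(\mathbb F_q)$, for every prime power $q$. For different $q$, the boundaries are not homeomorphic and the buildings are not quasi-isometric. The same holds for every Kac--Moody group whose Weyl group is of noncompact hyperbolic type and has rank at least $4$.

(b) Let $P$ be a noncompact right-angled polyhedron of finite volume and dimension at least $3$, such as the regular ideal octahedron. Assign to each facet a finite group of order at least $3$, and form the graph product in which the groups of adjacent facets commute. Its Cayley graph with respect to the union of these groups is the chamber graph of a cusped building \cite[Ch.~18]{Dav}, and this graph depends only on $P$ and the orders. By \ref{QI}, two such graph products are quasi-isometric if and only if there is an isometry between the polyhedra which preserves the orders of the groups.
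\end{Num}

\end{document}
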